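# Gradient flow of the scalar renormalization group to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalization group flow of the general massless $\varphi^4$ theory in four dimensions is a gradient flow with respect to a Riemannian metric, to all orders in perturbation theory. This answers a question of Wallace and Zia. The all-order identity known so far contains an antisymmetric tensor in addition to the metric, and the possibility of removing it had only been tested at finite loop order. We express variations of the theory as integrated insertions with state-independent corrections, and apply this to couplings that vary over a sphere. The potential and the metric are then given by derivatives of the free energy. We prove the same result for long-range models in one, two and three dimensions. In $4-\varepsilon$ dimensions we deduce it from the local renormalization group equation of Jack and Osborn.

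## 1 Introduction

Consider $N$ massless scalar fields in four dimensions with interaction $\frac1{4!}\lambda_{ijkl}\varphi_i\varphi_j\varphi_k\varphi_l$. Let $\lambda^I$ be orthonormal coordinates for the norm $|\lambda|^2=\lambda_{ijkl}\lambda_{ijkl}$. A change of scale moves the couplings along the beta function $\beta^I(\lambda)$, which is ambiguous by an infinitesimal $O(N)$ rotation. The ambiguity is fixed by requiring that no divergence of a current appear in the trace anomaly. The resulting vector field is called $B^I(\lambda)$ [2, 5].

Wallace and Zia [1] asked whether this flow is a gradient flow, that is, whether
$$\partial_I A=G_{IJ}\,B^J \tag{1}$$
for some function $A$ and some Riemannian metric $G$. They verified this to three loops. At higher orders (1) is overdetermined, and it imposes relations between the contributions of different Feynman graphs.

The strongest general result is due to Jack and Osborn [2, 3, 4]. Their Weyl consistency conditions give
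$$\partial_I\tilde A=(\chi_{IJ}+\partial_Iw_J-\partial_Jw_I)\,B^J ,$$
with $\chi$ symmetric and positive at weak coupling. This shows that $\tilde A$ is monotone, but the antisymmetric term prevents one from concluding (1). Equation (1) has since been studied graph by graph up to six loops, where the difference between $\beta$ and $B$ is essential [6, 7, 8]. It has recently been examined in the loop expansion of long-range models as well [9]. To our knowledge, no argument valid at all orders has been given. We prove the following.

**Theorem 1 (Gradient formula).** *For every $N$ there are $O(N)$-covariant formal power series $A(\lambda)$ and $G_{IJ}(\lambda)$, with*
$$G_{IJ}=G_{JI}=\delta_{IJ}+O(\lambda),$$
*such that the function $B$ of four-dimensional $\varphi^4$ theory satisfies (1).*

Some comments on this statement:

- **Integrability.** The conditions on $B$ obtained by eliminating $A$ and $G$ from (1) hold at every loop order, including orders at which $B$ has not been computed.
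- **Explicit form.** Both $A$ and $G$ are constructed from the free energy on a sphere, see (12).
- **Critical exponents.** At a zero of $B$, equation (1) makes the stability matrix $\partial_JB^I$ self-adjoint with respect to $G$.
- **$\varepsilon$-expansions.** The proof extends to long-range models (Theorem 2). It also extends to dimension $4-\varepsilon$ (Theorem 3), where we rely on one result quoted from the physics literature.

Like Holland and Hollands [10], we treat coupling derivatives as integrated insertions. They showed that the derivative of an operator product with respect to the coupling is a single integrated insertion of the interaction, with corrections that are fixed at short distances and do not depend on the state. We prove a similar statement for position-dependent variations, and use its state independence twice. First, the flat-space function $B$ also governs the theory on a sphere. Second, the corrections are the same on spheres of all radii, so comparing two radii removes the conformal anomaly. What remains relates a first derivative of the free energy to a *second* derivative contracted with $B$. A second derivative is symmetric, and this is the origin of the symmetry of $G$.

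In one dimension, the use of a conformal vector field of the circle to obtain a gradient formula is due to Friedan and Konechny [11] and to Cuomo, Komargodski and Raviv-Moshe [12]. Related identities on spheres appear in [13, 14]. In four dimensions one must also deal with the anomaly, with currents, and with the mass terms generated by curvature, without losing the symmetry of $G$.

Section 2 sets up the renormalization and defines $B$. Section 3 proves Theorem 1, and Section 4 treats the $\varepsilon$-expansions. The renormalization statements are proved in the appendices by the position-space method of [15, 16].

**Notation and conventions.** All identities hold in the sense of formal power series in the couplings. We write $d$ for the dimension, so $d=4$ until Section 4. A *chart* is a Cartesian coordinate system on $\mathbb R^d$ or a stereographic one on $S^d$. Möbius maps include reflections. A bar denotes the mean over the sphere, and $V_K$ stands for the collection $(V_i)_{i\in K}$.

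## 2 The renormalization framework

### 2.1 Interactions and their products

We work on $\mathbb R^4$ or $S^4$, with a metric $\gamma$ that reads $e^{2\ell(x)}dx^2$ in a chart. On flat space, $e^{\ell}$ plays the role of the renormalization scale. The field $\varphi$ is a smooth conformal density of weight one. In a chart, the conformal Laplacian and its Green's function are
$$P=-\partial^2,\qquad C(x,y)=\frac1{4\pi^2|x-y|^2}.$$

An *interaction* is a local functional, even in $\varphi$, built from monomials of dimension at most four with smooth compactly supported coefficients. After integration by parts it has a unique form
$$V=\int\Big(\tfrac1{4!}\lambda_{ijkl}\varphi_i\varphi_j\varphi_k\varphi_l+k^{\mu\nu}_{ij}\partial_\mu\varphi_i\partial_\nu\varphi_j+a^\mu_{ij}\varphi_i\partial_\mu\varphi_j+m_{ij}\varphi_i\varphi_j\Big)d^4x+\text{const}. \tag{2}$$
Here $\lambda$ and $m$ are symmetric, $k$ is symmetric in both pairs of indices, and $a$ is antisymmetric. We assign weight 0 to $\lambda$, $k$, $\ell$ and test functions, weight 1 to $a$, $\varphi$ and each derivative, and weight 2 to $m$. Constants have empty support.

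For polynomial functionals with disjoint supports, $U\star U'$ is their Wick product, the sum over all sets of contractions between $U$ and $U'$ with $C$. We also use
$$\varphi(x)\star U=\varphi(x)U+\int C(x,y)\frac{\delta U}{\delta\varphi(y)}\,d^4y .$$

**Definition 1.** Let $E$ be an expression that is multilinear in some interactions and test functions, depends on $\gamma$, and takes values in polynomial functionals of $\varphi$. We call $E$ *admissible* if the following hold.

(a) It is covariant under $O(N)$, and under Möbius maps acting simultaneously on $\gamma$, $\varphi$ and the arguments.

(b) In a chart it is a finite sum of terms $\int t(x_1,\dots,x_n)\prod_i f_i(x_i)Q_i(x_i)$. Here $t$ is a translation invariant distribution, $f_i$ is a coefficient of the $i$-th argument, and $Q_i$ is a monomial in $\varphi$, $\ell$ and their derivatives.

We say that the arguments *split* if they form two non-empty groups with disjoint supports.

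On the sphere, a sufficiently fine partition of unity reduces any multilinear expression to terms whose arguments all lie in one chart. The next two statements are proved in Appendix A.

**Lemma 1.** *An admissible expression that vanishes whenever its arguments split is an interaction. It is the integral of a differential polynomial of weight four, and it is unchanged under $\ell\to\ell+\mathrm{const}$. In particular, its coefficients $\lambda,k,a,m$ contain $\ell$ only through derivatives.*

**Proposition 1.** *There are symmetric admissible products $T(V_1,\dots,V_n)$, with $T(\emptyset)=1$ and $T(V)=V$, such that*
$$T(V_K,V_{K'})=T(V_K)\star T(V_{K'}) \tag{3}$$
*whenever the two groups have disjoint supports. They are obtained by minimal subtraction at $\delta=0$ from the Feynman rules with propagator*
$$C_\delta(x,y)=C(x,y)\big(e^{\ell(x)+\ell(y)}|x-y|^2\big)^\delta . \tag{4}$$

The generating functional, and its version with one insertion $U$, are
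$$S(V)=\sum_n\frac{(-1)^n}{n!}T(V,\dots,V),\qquad S(V;U)=-\frac{d}{dt}S(V+tU)\Big|_{t=0}.$$

### 2.2 Variations as insertions

Let $\delta_\sigma$ be the derivative along $\ell\to\ell+t\sigma$ at fixed $V$. For a matrix-valued function $\alpha$, let $\delta_\alpha$ be the derivative along $\varphi\to\varphi+t\alpha\varphi$.

**Proposition 2 (Action principle).** *There are formal power series $z_\sigma(V)$ and $r_\alpha(V)$, linear in $\sigma$ and $\alpha$ respectively, whose Taylor coefficients are admissible and local as in Lemma 1, such that*
$$\delta_\sigma S(V)=S\big(V;z_\sigma(V)\big),\qquad S\big(V;r_\alpha(V)\big)=\int P\varphi\cdot\alpha\,\big(\varphi\star S(V)\big). \tag{5}$$
*They satisfy $z_\sigma(V)=O(V^2)$ and $r_\alpha(V)=\int(\alpha\varphi)\cdot P\varphi+O(V)$. For constant antisymmetric $\alpha$ on the sphere, $r_\alpha(V)=\delta_\alpha V$.*

This resembles the principle of [10]. Lorentzian relatives are found in [17, 18], and the proof is in Appendix B. The second identity says that $r_\alpha$ is the insertion generated by a field redefinition. Its right side vanishes at $\varphi=0$.

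### 2.3 The function $B$

Take $V$ with $k=a=0$. Counting weights and using rotation covariance, Lemma 1 gives the following information on the coefficients of $z_\sigma(V)$:

- The quartic coefficient is $\sigma$ times a power series in $\lambda(x)$.
- The coefficient $k^{\mu\nu}$ is $\sigma\delta^{\mu\nu}$ times such a series.
- The coefficient $a$ is a combination of $\partial\sigma$, $\sigma\,\partial\lambda$ and $\sigma\,\partial\ell$, with such series as coefficients.

The same holds for $r_\alpha$, with $\alpha$ in place of $\sigma$. The leading term $\int(\alpha\varphi)\cdot P\varphi$ has $k^{\mu\nu}=\delta^{\mu\nu}\alpha_{\rm sym}$ and $a=-\partial\alpha_{\rm anti}$. Solving order by order, we therefore find a unique matrix series $\alpha_0(\lambda)=O(\lambda^2)$ such that
$$\Theta_\sigma(V):=z_\sigma(V)+r_{\sigma\alpha_0(\lambda)}(V) \tag{6}$$
has $k=0$ and has no term $\partial\sigma$ in its coefficient $a$. Note that $\Theta_\sigma(V)=O(V^2)$.

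**Definition 2.** The quartic coefficient of $\Theta_\sigma(V)$ is $\sigma B(\lambda)$.

**Remark.** The insertion $\Theta_\sigma$ is the trace anomaly, with the field equations used to remove the kinetic term and the divergence of the current. This is the definition of $B$ in [2, 5]. If only the symmetric part of $\alpha_0$ is used, (5) is the Callan–Symanzik equation and the quartic coefficient is $\sigma\beta$. By the last statement of Proposition 2, the antisymmetric part adds an infinitesimal rotation of $\lambda$. Other mass-independent schemes are related to ours by a change of coordinates $\lambda\to\lambda+O(\lambda^2)$, under which $B$ is a vector field [4]. Since (1) is tensorial, the choice of scheme is immaterial.

## 3 Derivation of the gradient formula

### 3.1 Variation of the free energy under conformal maps

Let $\gamma_1$ be the round metric on the unit sphere. We use it to identify densities with functions, and to write interactions in the form (2) with covariant derivatives. Define
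$$W_R(V)=-\log S(V)\big|_{\varphi=0,\ \gamma=R^2\gamma_1},\qquad \widehat W=R\,\partial_RW_R\big|_{R=1}.$$
Both functionals are rotation invariant. Adding a constant to $V$ adds the same constant to $W_R$, and so leaves $\widehat W$ unchanged. Primes will denote derivatives with respect to $V$.

Let $\omega$ be a Cartesian coordinate restricted to the sphere, and put $\xi=-\nabla\omega$. Then $\mathcal L_\xi\gamma_1=2\omega\gamma_1$, and integration by parts gives
$$\overline{\xi\cdot\nabla\omega}=-d\;\overline{\omega^2}. \tag{7}$$

**Proposition 3.** *For $V$ with coefficients $\lambda(x),m(x)$ and $k=a=0$, put $X(V)=\mathcal L_\xi V-\Theta_\omega(V)$. Then*
$$\widehat W'(V)[X(V)]=0 . \tag{8}$$
*The coefficients of $X(V)$ are*
$$X_\lambda=\xi\cdot\nabla\lambda-\omega B(\lambda),\qquad X_m=\xi\cdot\nabla m+2\omega m+O(V^2),\qquad X_a=\omega\,\rho_I(\lambda)\nabla\lambda^I,\qquad X_k=0,$$
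*for some power series $\rho_I$.*

*Proof.* By Möbius covariance, $W_R$ does not change when $V$ and $\gamma$ are both pulled back along the flow of $\xi$. Hence
$$W_R'[\mathcal L_\xi V]+\delta_\omega W_R=0 .$$
At $\varphi=0$, the two identities (5) read $\delta_\omega W_R=-W_R'[z_\omega]$ and $W_R'[r_\alpha]=0$. The latter holds for every function $\alpha$, in particular for $\alpha=\omega\alpha_0(\lambda(x))$. Therefore $W_R'[X(V)]=0$.

A change of $R$ shifts $\ell$ by a constant. By Lemma 1, $X(V)$ is thus independent of $R$, and differentiating in $R$ gives (8).

The stated coefficients follow from Section 2.3. To evaluate $X_a$ at a point, use a chart centred at that point, so that $\partial\ell=0$ there. ∎

The anomaly is the constant term of $X(V)$. It is present in the identity for $W_R$, but it does not contribute to (8).

### 3.2 Variation with respect to the couplings

For constant couplings $s=(\lambda,m)$ and constant directions $\tau=(v,n)$, define
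$$f(s)=\widehat W(s),\qquad h_s(\tau,\tau')=\frac{\widehat W''(s)[\omega\tau,\omega\tau']}{\overline{\omega^2}} .$$
The form $h_s$ is symmetric. Below, $O_j$ denotes terms of order at least $j$ in $s$.

**Proposition 4.** *There are a vector $b(s)$ and a linear map $c(s)$ of the form*
$$b=\big(-B,\ 2m+O_2\big),\qquad c\,(v,n)=\big(-(d+\partial B)v,\ (2-d)n+O_1\big), \tag{9}$$
*such that, for all $\tau$,*
$$\partial f\cdot(c\,\tau)=-h(b,\tau). \tag{10}$$

*Proof.* For constant $s$ we have $X_a=0$. The coefficient $X_m$ is a rotation covariant differential operator applied to the spherical harmonic $\omega$, and is therefore a multiple of $\omega$. Up to a constant term, $X(s)=\omega\,b(s)$ with $b$ as in (9).

Insert $s+t\omega\tau$ into (8) and differentiate at $t=0$:
$$\widehat W''(s)[\omega b,\omega\tau]+\widehat W'(s)[\dot X]=0,\qquad \dot X=\frac{d}{dt}X(s+t\omega\tau)\Big|_{t=0}.$$
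The linear functional $\widehat W'(s)$ is rotation invariant, so we may replace $\dot X$ by its average over rotations. A vector field averages to zero, and hence $\dot X_a$ drops out. Define $c\tau$ by
$$\big(\overline{\dot X_\lambda},\overline{\dot X_m}\big)=\overline{\omega^2}\;c\tau .$$
This gives (10). The form of $c$ follows from Proposition 3 and (7). ∎

It remains to eliminate the mass and the factor $d+\partial B$. With Section 4 in mind, we allow a formal parameter $\varepsilon$, which is zero for now.

**Lemma 2.** *Let $B=-\varepsilon\lambda+O(\lambda^2)$, let $h$ be symmetric, and assume (9) and (10). Suppose that $d=4+O(\varepsilon)$, or that $d>0$ and the variable $m$ is absent. Then (1) holds with a symmetric $G$, and*
$$G|_{\lambda=0}(v,v)=\partial_\lambda^2f(0)(v,v)-h_0\big((v,0),(v,0)\big). \tag{11}$$

*Proof.* Consider the vector field
$$Y=c\,b=\big((d+\partial B)B,\ 2(2-d)m+O_2\big).$$
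We first find a graph $m=m_*(\lambda)$ to which $Y$ is tangent. The condition is
$$Y_m(\lambda,m_*)=\partial m_*\cdot Y_\lambda(\lambda).$$
Let $m_j$ be the part of $m_*$ of degree $j$. The degree $j$ part of this equation expresses
$$\big[2(2-d)+j\varepsilon(d-\varepsilon)\big]m_j$$
in terms of $m_1,\dots,m_{j-1}$. The bracket is invertible, so there is a unique solution with $m_*(0)=0$, and it is $O(\lambda^2)$. If $m$ is absent, this step is omitted.

From now on everything is evaluated on the graph. Let $J(v)=(v,\partial m_*\cdot v)$ be its tangent map. Tangency means $c\,b=J\big((d+\partial B)B\big)$. By (9) the map $c$ is invertible, so we can define
$$\iota(v)=-c^{-1}J\big((d+\partial B)v\big).$$
Then $\iota(B)=-b$. Put $F(\lambda)=f(\lambda,m_*(\lambda))$. Equation (10) with $\tau=\iota(v)$ becomes
$$\partial F\cdot(d+\partial B)v=-h(\iota B,\iota v).$$
By the Leibniz rule, the left side is $\partial_v\big(d\cdot F+B\cdot\partial F\big)-\partial^2F(v,B)$. Hence (1) holds with
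$$\boxed{\,A=(d+B\cdot\partial)F,\qquad G(v,v')=\partial^2F(v,v')-h(\iota v,\iota v')\,} \tag{12}$$
and this $G$ is symmetric.

At $\lambda=0$ we have $\iota(v)=(v,0)$. Also $\partial f(0)=0$, by (10) at $s=0$. Together with $m_*=O(\lambda^2)$ this gives (11). ∎

*Proof of Theorem 1.* Proposition 4 and Lemma 2 give (1) with a symmetric $G$, and every step is $O(N)$-covariant. We only have to evaluate (11).

Let $|x-y|$ now denote chordal distance on the unit sphere $S^d$. By the Funk–Hecke formula, the kernel $|x-y|^{-2p}$ acts on harmonics of degree $l$ with eigenvalue
$$\kappa_l(p)=\pi^{d/2}\,2^{d-2p}\,\frac{\Gamma(\frac d2-p)\,\Gamma(l+p)}{\Gamma(p)\,\Gamma(l+d-p)} . \tag{13}$$
The part of $W_R$ that is quadratic in $\lambda$ is the finite part at $\delta=0$ of
$$-\frac{1}{2\cdot4!}\,\frac{R^{8\delta}}{(4\pi^2)^4}\iint\frac{\lambda(x)\cdot\lambda(y)}{|x-y|^{2(4-4\delta)}} .$$
For $d=4$ and $p=4-4\delta$, the eigenvalue $\kappa_0$ is regular at $\delta=0$, while $\kappa_1=\pi^2/(32\delta)+O(1)$. Applying $R\partial_R$ to the finite part replaces $\kappa_0$ by $0$ and $\kappa_1$ by $\pi^2/4$. The volume of $S^4$ is $8\pi^2/3$, so
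$$G|_{\lambda=0}(v,v)=\frac1{4!}\cdot\frac{1}{(4\pi^2)^4}\cdot\frac{\pi^2}{4}\cdot\frac{8\pi^2}{3}\,|v|^2=\frac{|v|^2}{36\,(4\pi)^4}. \tag{14}$$
Multiplying $A$ and $G$ by $36(4\pi)^4$ completes the proof. ∎

## 4 Gradient flows in the $\varepsilon$-expansion: examples

### 4.1 Long-range models

Let $d\in\{1,2,3\}$. The long-range model has propagator $|x-y|^{-(d-\varepsilon)/2}$ and a general quartic interaction. Let $\beta=-\varepsilon\lambda+O(\lambda^2)$ be its beta function in minimal subtraction.

**Theorem 2.** *There are formal power series $A$ and $G_{IJ}=G_{JI}=\delta_{IJ}+O(\lambda,\varepsilon)$ in $\lambda$ and $\varepsilon$ such that $\partial_IA=G_{IJ}\beta^J$.*

For $d=1$ this is a perturbative form of the formula of [11, 12].

*Proof.* Give $\varphi$ weight $d/4$, take $C=|x-y|^{-d/2}$, and set $\delta=\varepsilon/4$ in (4). We follow Appendix A with total weight $d$, but do not set $\delta=0$ at the end.

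A counterterm with $2j$ fields contains $d(1-j/2)$ derivatives. By covariance under $x\to-x$, this number is an even integer. Only two kinds of counterterm are therefore possible. One replaces $\lambda(x)$ by the bare coupling $\lambda_0(\lambda(x))$. The other is a field-independent term, which occurs only for $d=2$ and does not depend on $R$.

Put $\widehat W=W_1$ for odd $d$, and $\widehat W=R\partial_RW_R|_{R=1}$ for $d=2$. This functional is regular at $\varepsilon=0$ and does not involve the field-independent counterterm.

In a vacuum graph, each vertex depends on the metric only through $e^{\varepsilon\ell}\lambda_0$. Thus $\delta_\sigma$ acts on $\widehat W$ as the variation $\varepsilon\sigma\lambda_0$ of $\lambda_0$. This is the variation $-\sigma\beta$ of $\lambda$, where
$$\beta=-\varepsilon\,(\partial\lambda_0/\partial\lambda)^{-1}\lambda_0$$
is the usual beta function, which has no poles at $\varepsilon=0$. Möbius covariance now gives
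$$\widehat W'[\xi\cdot\nabla\lambda-\omega\beta]=0 .$$
The proof of Proposition 4 and Lemma 2 apply, with $B=\beta$ and no variable $m$.

To evaluate (11), use (13) with $p=d-\varepsilon$. For odd $d$,
$$\kappa_1-\kappa_0\longrightarrow d\,\pi^{d/2}2^{-d}\,\Gamma(-d/2)\neq0\qquad(\varepsilon\to0).$$
For $d=2$, the derivative $R\partial_R$ supplies a factor $2\varepsilon$, and $2\varepsilon(\kappa_1-\kappa_0)\to-\pi$. In each case $G$ starts with a non-zero multiple of $\delta_{IJ}$, by which we divide $A$ and $G$. ∎

### 4.2 Dimension $4-\varepsilon$

Here we use the local renormalization group equation of [2, 3, 4], which we quote and do not prove. It is derived there by the customary methods of dimensional regularization, and Theorem 3 has the same status.

For conformally coupled fields and minimal subtraction, the statement is as follows. The vacuum functional $W$, with position-dependent $\lambda,a,m$, is finite at $\varepsilon=0$, is diffeomorphism invariant, and satisfies
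$$\delta_\sigma W+W'[\Theta_\sigma]=\int\mathcal B_\sigma\,d\mathrm{vol}_\gamma . \tag{15}$$
The variation $\delta_\sigma$ rescales $\gamma$ by $e^{2\sigma}$ and $m$ by $e^{-2\sigma}$. At $a=0$, the insertion $\Theta_\sigma$ has quartic coefficient $\sigma(-\varepsilon\lambda+B)$ and vector coefficient $\sigma\rho_I\nabla\lambda^I$. Its mass coefficient is a local covariant expression of weight two, at least quadratic in the couplings. The density $\mathcal B_\sigma$ is local and covariant of weight four. Curvature has weight two.

**Theorem 3.** *Given (15), there are formal power series $A$ and $G_{IJ}=G_{JI}=\delta_{IJ}+O(\lambda,\varepsilon)$ such that*
$$\partial_IA=G_{IJ}\big(-\varepsilon\lambda^J+B^J\big).$$

*Proof.* On a sphere of radius $R$, with $R^2m$ held fixed, the right side of (15) is proportional to $R^{-\varepsilon}$. Put
$$\widehat W=(R\partial_R+\varepsilon)W_R\big|_{R=1}.$$
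Then the proof of Proposition 3 gives (8), with $-\varepsilon\lambda+B$ in place of $B$. Proposition 4 and Lemma 2 apply with $d=4-\varepsilon$.

The quadratic term of $W_R$ is now proportional to $R^{2\varepsilon}\kappa_l(4-2\varepsilon)$, plus a counterterm annihilated by $R\partial_R+\varepsilon$. Since $3\varepsilon\kappa_0\to0$ and $3\varepsilon\kappa_1\to\pi^2/4$, the leading metric is again (14). ∎

**The $O(N)$ model.** We can check the normalization (14). Take $\lambda_{ijkl}=g(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$. Then $|\lambda|^2=3N(N+2)g^2$, and the one-loop flow is $-\varepsilon g+(N+8)g^2/(4\pi)^2$. Integrating (1) with the metric (14) gives, at the Wilson–Fisher point,
$$F(g_*)-F(0)=\frac{A(g_*)-A(0)}{d}=-\frac{N(N+2)}{288\,(N+8)^2}\,\varepsilon^3+O(\varepsilon^4).$$
After multiplication by $\pi/2$, this is the leading change of the generalized sphere free energy $\tilde F$ computed by Giombi and Klebanov [20].

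## 5 Conclusions and outlook

We have shown that the flow of four-dimensional scalar theories is a gradient flow with a symmetric, positive metric at every order of perturbation theory. The input beyond the Weyl consistency conditions is global: the free energy on a sphere exists, and it is rotation invariant. Its second derivative along the first spherical harmonics then supplies the metric.

Several questions remain. We expect the argument to extend to Yukawa interactions, but we have not treated fermions or gauge fields. A construction of the products $T$ in non-integer dimension would put Theorem 3 on the same footing as Theorems 1 and 2. Finally, our results concern formal series. Formula (12) may make sense beyond perturbation theory, but we have no argument for the positivity of $G$ there.

## Appendix A: Construction of the renormalized products

*Proof of Lemma 1.* Work in a chart. The expression is a polynomial functional of the coefficients $f_i$, of $\varphi$ and of $\ell$, and its homogeneous parts have translation invariant distribution kernels.

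By Definition 1(b), each variable belonging to $\varphi$ or $\ell$ coincides with one of the $x_i$ on the support of such a kernel. A configuration in which the $x_i$ are not all equal has a product neighbourhood on which the arguments split. The kernels are therefore supported on the total diagonal. Hence the expression is the integral of a differential polynomial with constant coefficients.

Pulling back by $x\mapsto\varrho x$ multiplies a term of weight $q$ by $\varrho^{q-4}$ and replaces $\ell$ by $\ell+\log\varrho$. By covariance, the sum of all terms is unchanged. The functions $\varrho^p(\log\varrho)^j$ are linearly independent, so only weight four survives, and the expression is invariant under constant shifts of $\ell$.

The expression is even in $\varphi$, because $-1\in O(N)$. All weights are non-negative, so its monomials in $\varphi$ have dimension at most four, and it has the form (2). The coefficients in (2) are unique, so they too are invariant under shifts of $\ell$. ∎

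*Proof of Proposition 1.* For large $\operatorname{Re}\delta$, let $T^\delta(V_1,\dots,V_n)$ be the sum over all sets of contractions with $C_\delta$ between different factors of $V_1\cdots V_n$. Constants factor out of this product.

In a chart, each term is the integral of a smooth compactly supported function, entire in $\delta$, against $q^{\delta-j}$. Here $j$ is an integer and
$$q=\prod_{i<i'}|x_i-x_{i'}|^{2n_{ii'}},$$
where $n_{ii'}$ counts the contractions between $V_i$ and $V_{i'}$. For a non-negative polynomial $q$, the distribution $q^\delta$ continues meromorphically to the whole complex plane [19]. Hence so does $T^\delta$.

The kernel (4) is Möbius covariant. Expanding the factors $e^{\delta\ell}$ then shows that the Laurent coefficients of $T^\delta$ at $\delta=0$ are admissible. For split arguments, $T^\delta$ satisfies (3) with the Wick product $\star_\delta$ of $C_\delta$. This product is holomorphic in $\delta$, because $C_\delta$ is smooth and entire off the diagonal.

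Define counterterms recursively by $Z(V)=V$ and
$$Z(V_1,\dots,V_n)=-\,\text{pole part of }\sum_{\pi}T^\delta\big((Z(V_K))_{K\in\pi}\big),$$
where $\pi$ runs over the partitions of $\{1,\dots,n\}$ into at least two blocks. Let $T^\delta_{\rm ren}$ be the same sum over all partitions. By construction it is regular at $\delta=0$.

We show by induction that $Z(V_1,\dots,V_n)$ vanishes when its arguments split. Lemma 1 then makes each of its Laurent coefficients an interaction, so the recursion is well defined. Suppose the arguments split into groups $K$ and $K'$. By the induction hypothesis, partitions with a block meeting both groups do not contribute. The remaining ones sum to
$$T^\delta_{\rm ren}(V_K)\star_\delta T^\delta_{\rm ren}(V_{K'}),$$
which has no pole. This closes the induction.

The products $T=T^\delta_{\rm ren}|_{\delta=0}$ are admissible, and the last formula gives (3). ∎

## Appendix B: Proof of Proposition 2

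Let $D(u;V_1,\dots,V_n)$, $n\ge0$, be admissible and symmetric in the $V_i$, where $u$ is a test function. Suppose that
$$D(u;V_K,V_{K'})=D(u;V_K)\star T(V_{K'}) \tag{16}$$
whenever the supports of $V_{K'}$ are disjoint from those of $u$ and $V_K$. Define $z$ recursively by
$$D(u;V_1,\dots,V_n)=\sum_{L\subset\{1,\dots,n\}}T\big(z(u;V_L),V_{L^c}\big). \tag{17}$$
The term with $L^c=\emptyset$ is $z(u;V_1,\dots,V_n)$ itself.

We claim that $z$ vanishes when its arguments split, so that Lemma 1 applies to it. Assume this for fewer than $n$ interactions, and consider a splitting as in (16) with $K'\neq\emptyset$. Terms with a proper subset $L$ meeting $K'$ vanish. By (3) and (16),
$$z(u;V_1,\dots,V_n)=\Big[D(u;V_K)-\sum_{L\subset K}T\big(z(u;V_L),V_{K\setminus L}\big)\Big]\star T(V_{K'}).$$
The bracket is zero by (17) for $V_K$, which proves the claim. Summing (17) with weights $(-1)^n/n!$ gives
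$$D_u(V)=S\big(V;z_u(V)\big)$$
for the corresponding generating series. We apply this twice.

**Variation of the metric.** Take $D_\sigma(V)=\delta_\sigma S(V)$. The product $\star$ does not depend on $\ell$, and $T(V_{K'})$ depends on $\ell$ only near the supports of $V_{K'}$. Differentiating (3) therefore gives (16). Since $T(\emptyset)$ and $T(V)$ do not depend on $\ell$, we have $z_\sigma=O(V^2)$.

**Field redefinitions.** Put $e_\alpha(V)=\int(\alpha\varphi)\cdot P\varphi+\delta_\alpha V$, and take
$$D_\alpha(V)=S\big(V;e_\alpha(V)\big)-\int P\varphi\cdot\alpha\,\big(\varphi\star S(V)\big).$$
Its Taylor coefficients are admissible. The only new kernels are the products $C(x_0-x_i)\,t(x_1,\dots,x_n)$, which are tensor products after a linear change of variables.

The first term satisfies (16) by (3), since $\delta_\alpha V_i=0$ for $i\in K'$. For the second term, use (3) and the associativity of $\star$. The one discrepancy is the contraction of $P\varphi(x)$ with $T(V_{K'})$. Since $PC$ is the identity, this contraction is $\delta T(V_{K'})/\delta\varphi(x)$, and it vanishes on the support of $\alpha$. So (16) holds.

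We obtain a local series $z_\alpha$, and $r_\alpha=e_\alpha-z_\alpha$ satisfies (5). As $D_\alpha(0)=0$, the leading term of $r_\alpha$ is as stated.

Finally, let $\alpha$ be constant and antisymmetric on the sphere. Then $\int(\alpha\varphi)\cdot P\varphi=0$. The first term of $D_\alpha$ equals $-\delta_\alpha S(V)$, by $O(N)$ covariance. The integral in the second term also equals $-\delta_\alpha S(V)$, because $PC$ is the identity. Hence $D_\alpha=0$ and $r_\alpha(V)=\delta_\alpha V$. ∎
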